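\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\E{{\mathbb{E}}}
\def\P{{\mathbb{P}}}
\def\R{{\mathbb{R}}}
\def\F{{\mathbb{F}}}
\def\cA{{\mathcal{A}}}
\def\cB{{\mathcal{B}}}
\def\cF{{\mathcal{F}}}
\def\cG{{\mathcal{G}}}
\def\cT{{\mathcal{T}}}
\newcommand{\eps}{\epsilon}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}
\title{Bernoulli graphings of non-amenable transitive graphs are not local-global limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sequence of bounded degree graphs converges locally-globally if the sets of local statistics of their vertex colorings converge. Every such limit is represented by a graphing. The basic graphing attached to a transitive graph is its Bernoulli graphing, whose colorings are the factors of iid. Hatami, Lov\'asz and Szegedy asked whether every graphing is a limit, and proposed the Bernoulli graphing of the $d$-regular tree as the limit of random $d$-regular graphs. This paper shows that, for every $d\ge 3$, no sequence of finite graphs converges to it. More generally, the Bernoulli graphing of a unimodular transitive graph is a local-global limit if and only if the graph is amenable. The obstruction is a local rule which can be satisfied on every finite graph, but whose solutions are too rigid to be approximated by a factor of iid.
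\end{abstract}

\noindent
{\bf Keywords}: local-global convergence, graphings, factors of iid, rigid colorings\\
{\bf MSC}: 05C63, 37A50, 60C05

\tableofcontents

\section{Introduction}

Local convergence of bounded degree graphs was introduced in \cite{BS}. It does not detect properties such as bipartiteness or expansion. A finer notion which does, now called local-global convergence, was proposed in \cite{BR} and developed by Hatami, Lov\'asz and Szegedy \cite{HLS}.

To define it, let $F$ be a finite graph. A coloring of $V(F)$ with $k$ colors, not necessarily proper, determines the law of the colored $r$-ball around a uniformly random vertex, taken up to rooted isomorphism. Let $Q_{r,k}(F)$ be the set of all these laws. A {\bf graphing} $\cG$ is a bounded degree Borel graph on a standard probability space $(X,\mu)$ such that $\int_A \deg_B\,d\mu=\int_B\deg_A\,d\mu$ for all Borel $A,B\subset X$. Here $\deg_B(x)$ is the number of neighbors of $x$ in $B$. Define $Q_{r,k}(\cG)$ as before, using Borel colorings and then taking the closure. We say that
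\begin{itemize}
\item $\cG$ is a {\bf local-global limit} if there are finite graphs $F_n$ of uniformly bounded degree with $Q_{r,k}(F_n)\to Q_{r,k}(\cG)$ for all $r,k$, in the Hausdorff metric induced by total variation;
\item $\cG$ and $\cG'$ are {\bf local-global equivalent} if $Q_{r,k}(\cG)=Q_{r,k}(\cG')$ for all $r,k$.
\end{itemize}

Throughout the paper, $G=(V,E)$ is an infinite, connected, locally finite, vertex-transitive graph with a root $o$. It is {\bf amenable} if it has finite vertex sets with arbitrarily small ratio of boundary to volume. It is {\bf unimodular} if it obeys the mass transport principle
$$\sum_{v}m(o,v)=\sum_v m(v,o)$$
for every $\Aut(G)$-invariant $m:V\times V\to[0,\infty]$. Cayley graphs, including the $d$-regular tree $T_d$, are unimodular.

Suppose $G$ is unimodular and label its vertices by iid uniform elements of $[0,1]$. The {\bf Bernoulli graphing} $\cB(G)$ is the space of rooted labeled copies of $G$ up to isomorphism, in which two points are adjacent if they differ by moving the root along an edge. Its Borel colorings are the factors of iid on $G$. So $Q_{r,k}(\cB(G))$ describes what randomized local algorithms can achieve on graphs that look locally like $G$.

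It is proven in \cite{HLS} that every local-global convergent sequence has a limit graphing, and the converse is posed there as a question. The same work proposed $\cB(T_d)$ as the limit of random $d$-regular graphs. Gamarnik and Sudan \cite{GS} refuted this for large $d$ (see also \cite{RV}). Their argument uses the large independent sets of random graphs, so it does not exclude other sequences of graphs. Kun and Thom \cite{KT} used property (T) to construct graphings that are not local-global limits. Further examples follow from the failure of the Aldous--Lyons conjecture \cite{BCLV,BCV}, but these cannot be acyclic \cite{EL}. As far as we know, it has remained open whether $\cB(T_d)$ is a local-global limit, and even whether every acyclic graphing is one. We prove:

\begin{thm}\label{thm:main}
Let $G$ be unimodular. Then $\cB(G)$ is a local-global limit if and only if $G$ is amenable. In particular, $\cB(T_d)$ is not a local-global limit for any $d\ge 3$.
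\end{thm}

\begin{remark}
The amenable direction is known (see \S\ref{sec:reduction}). The contribution of this paper is the converse.
\end{remark}

\begin{remark}
It follows that random $d$-regular graphs do not converge to $\cB(T_d)$, even along a subsequence. This extends the conclusion of \cite{GS} from large $d$ to all $d\ge 3$.
\end{remark}

On trees, the Bernoulli graphing is one of many examples.

\begin{thm}\label{thm:many}
For every $d\ge 3$ there are continuum many pairwise local-global inequivalent ergodic graphings whose components are copies of $T_d$ and which are not local-global limits.
\end{thm}

\subsection{Local rules}

A {\bf local rule} consists of a finite alphabet $\cA$, a radius $r$ and a list of allowed isomorphism types of rooted $\cA$-colored $r$-balls. A coloring {\bf obeys} the rule at $v$ if its $r$-ball at $v$ is allowed. Otherwise it {\bf violates} the rule at $v$. A {\bf solution} is a coloring that obeys the rule everywhere. Theorem \ref{thm:main} will follow from:

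\begin{thm}\label{thm:rule}
Let $G$ be unimodular and non-amenable, of degree $d$. There exist a local rule and $\eps>0$ such that
\begin{enumerate}
\item every finite graph of maximum degree at most $d$ has a solution;
\item every factor of iid coloring of $G$ violates the rule at $o$ with probability at least $\eps$.
\end{enumerate}
\end{thm}

Thus a coloring theorem can hold for all finite graphs of maximum degree $3$ and yet fail for measurable colorings of $\cB(T_3)$, even when errors are allowed on a set of small measure.

\subsection{Rigid solutions of sparse constraint systems}

A related use of rigidity appears in the work of Airey, Bowen and Lin \cite{ABL}. They distinguish two sequences of hyper-graphs with the same local limit by counting proper 2-colorings, in a regime where these colorings are plentiful but rigid. Their proof of rigidity, which builds on \cite{CZ}, has two parts. The first is forcing: changing the color of a core vertex requires a further change in each of at least three edges. The second is expansivity: a small set of vertices does not contain enough edges to absorb all of these changes. As a result, another solution differs from the planted one on either a negligible or a macroscopic part of the core.

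We use two analogous steps to distinguish a graphing from all finite graphs. A gap in the possible distances between solutions is an obstacle for factors of iid, because resampling the labels moves a factor continuously to an independent copy of itself. This last observation is due to Gamarnik and Sudan \cite{GS}.

Our constraints are linear, and are modeled on the expander codes of Tanner \cite{Ta} and Sipser--Spielman \cite{SS}. Linear codes have been used on non-amenable groups before. Bartholdi \cite{Ba} constructs underdetermined linear systems with no nonzero finitely supported solution. Austin, Bowen and Shriver \cite{ABS} use parity-check codes to obtain shattered model spaces over random sofic approximations.

There are three new difficulties.
\begin{itemize}
\item Solutions must exist on every finite graph, so moment computations are unavailable. Instead, each vertex may discard a quarter of its equations. Rado's theorem shows that the remaining equations can be chosen to be linearly independent.
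\item An unlabeled graph has no coordinates in which to write equations. The solution has to supply them, and they have to be rigid too. We achieve this by encoding all of the choices made at a vertex in the right-hand sides of its equations.
\item Automorphisms of $G$ carry solutions to solutions, and may move few vertices. So in general rigidity holds only up to a displacement, which we control with an entropy inequality.
\end{itemize}

\subsection{The rule}\label{sec:rule}

Fix integers $K\ge 16$ and $L\ge 2$, and let $s=\lfloor K/16\rfloor$. We define a rule $\Pi(K,L)$ for simple graphs $H$ of maximum degree at most $K$. From now on, adjacency $u\sim v$, distance $\dist(u,v)$ and balls $B(v,j)$ refer to $H$. In the applications, $H$ is an auxiliary graph on the vertex set of $G$.

Let $C$ be a set of $K^{2L+1}$ {\bf names}. A {\bf tag} is a triple $\tau=(c,N,I)$ with
$$c\in C,\qquad N\subset C,\qquad I\subset\{1,\ldots,4s\},\quad |I|=3s.$$
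Let $\cT$ be the set of tags. Choose a finite field $\F$ and a matrix $M$ over $\F$, with rows indexed by $\{1,\ldots,4s\}$ and columns indexed by $C\sqcup\cT$, such that every square submatrix of $M$ is invertible. For example, take $\F$ large and $M_{ij}=(\alpha_i-\beta_j)^{-1}$, where the elements $\alpha_i,\beta_j$ are all distinct (a Cauchy matrix).

The alphabet is $\cA=\cT\times\F^C$. For a coloring $z:V(H)\to\cA$ write $z(v)=(\tau_v,x_v)$ and $\tau_v=(c_v,N_v,I_v)$.

\begin{defn}
The coloring $z$ obeys $\Pi(K,L)$ at $v$ if the following hold.
\begin{itemize}
\item[(R1)] The names $c_u$, for $u\in B(v,L)$, are pairwise distinct.
\item[(R2)] $N_v=\{c_u:u\sim v\}$, the vector $x_v$ vanishes outside $N_v$, and $x_v(c_u)=x_u(c_v)$ for every $u\sim v$.
\item[(R3)] If $v$ has degree $K$, then
\begin{equation}\label{eqn:check}
\sum_{a\in C}M_{i,a}\,x_v(a)=M_{i,\tau_v}\qquad\textrm{for all } i\in I_v.
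\end{equation}
\end{itemize}
\end{defn}

Informally, every edge carries an element of $\F$, and every vertex of degree $K$ imposes $3s$ affine equations on its edges. The right-hand sides depend on the whole tag, including the choice of equations.

\subsection{The key lemma and an outline}

Let $\omega$ be an $\Aut(G)$-invariant random labeling of $V$. A {\bf factor} of $\omega$ is a random function $v\mapsto\phi(\omega,v)$, where $\phi$ is measurable and $\phi(g\omega,gv)=\phi(\omega,v)$ for all $g\in\Aut(G)$. It has {\bf finite range} if $\phi(\omega,o)$ depends on finitely many labels. The {\bf spectral radius} of a $K$-regular graph $H$ is the norm on $\ell^2(V(H))$ of the operator
$$Pf(v)=K^{-1}\sum_{u\sim v}f(u).$$
We fix the constants
$$\rho=2^{-6},\qquad \delta=2^{-12}.$$

Write $|u-v|$ for distance in $T_d$. For $0\le\theta<1$, let $\xi^\theta$ be the centered Gaussian labeling of $T_d$ with covariance $\theta^{|u-v|}$. Let $\cG_\theta$ be the graphing defined like $\cB(T_d)$, but with labels $\xi^\theta$. Its Borel colorings are the factors of $\xi^\theta$, and $\cG_0$ is isomorphic to $\cB(T_d)$.

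\begin{lem}[Key Lemma]\label{lem:key}
\leavevmode
\begin{enumerate}
\item For all $K\ge 16$ and $L\ge 2$, every finite simple graph of maximum degree at most $K$ has a solution of $\Pi(K,L)$.
\item Let $d\ge 3$ and $0\le\theta<1$. There exist $R$, with $K:=d(d-1)^{R-1}\ge 16$, and $\eps>0$ such that the following holds. If $H$ joins the vertices of $T_d$ at distance exactly $R$, then every $\cA$-valued factor of $\xi^\theta$ violates $\Pi(K,2)$ on $H$ at $o$ with probability at least $\eps$.
\item Let $G$ be unimodular and let $H$ be an $\Aut(G)$-invariant $K$-regular simple graph on $V$ with spectral radius at most $\rho$. There exist $L$ and $\eps>0$ such that every $\cA$-valued factor of iid violates $\Pi(K,L)$ on $H$ at $o$ with probability at least $\eps$.
\end{enumerate}
\end{lem}

In part (3), $K\ge 16$ is automatic because $K^{-1}=\|P1_{\{o\}}\|^2\le\rho^2$.

The expansivity estimates are in \S\ref{sec:expansivity}, and the theorems are deduced from the Key Lemma in \S\ref{sec:reduction}. Part (1) is proven in \S\ref{sec:finite}. The forcing argument is in \S\ref{sec:forcing}. Part (2) then follows by interpolation in \S\ref{sec:trees}, which completes the proof for trees. Part (3) is proven in \S\ref{sec:general}, using an entropy inequality from Appendix \ref{sec:entropy}.

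\section{Expansivity}\label{sec:expansivity}

This section constructs the auxiliary graphs and shows that small factor sets expand in them. Assume $G$ is unimodular.

For an invariant labeling $\omega$, let $L^2_0(\omega)$ be the Hilbert space of square-integrable real factors of $\omega$ with mean zero. The inner product is $\langle f,f'\rangle=\E[f(o)f'(o)]$. Conditioning on the labels in large balls of $G$ shows that the finite range factors are dense. If $H$ is an invariant $K$-regular graph on $V$, then $P$ acts on $L^2_0(\omega)$, and it is self-adjoint by mass transport.

A {\bf factor set} is a random set $A\subset V$ whose indicator is a factor. Its {\bf density} is $\P(o\in A)$. Let $A^+$ be the set of vertices with at least $s$ neighbors in $A$. The main estimate is:

\begin{lem}\label{lem:expansivity}
Suppose $K\ge 16$ and $P$ has norm at most $\rho$ on $L^2_0(\omega)$. If a factor set $A$ has density $a\le\delta$, then $A^+$ has density at most $a/2$.
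\end{lem}

\begin{proof}
Since $s/K\ge 1/32$, Markov's inequality gives
\[
\P(o\in A^+)\le 2^{10}\,\E[(P1_A(o))^2]\le 2^{10}(a^2+\rho^2a)\le a/4+a/4.\qedhere
\]
\end{proof}

The next three lemmas provide the hypothesis. The first is standard (see \cite{LN}), and the second follows an argument of Thom \cite{Th}.

\begin{lem}\label{lem:iid}
If $\omega$ is iid and $H$ has spectral radius at most $\rho$, then $P$ has norm at most $\rho$ on $L^2_0(\omega)$.
\end{lem}

\begin{proof}
Let $f\in L^2_0(\omega)$ have finite range. Then $\E[f(o)f(v)]=0$ for $v$ outside a finite set $W$. So
$$\langle f,P^{2n}f\rangle=\sum_{v\in W}P^{2n}(o,v)\,\E[f(o)f(v)]\le |W|\,\|f\|^2\rho^{2n}$$
for all $n$. Therefore the spectral measure of $f$ is supported in $[-\rho,\rho]$, and $\|Pf\|\le\rho\|f\|$. The lemma follows by density.
\end{proof}

For any graph $F$, let $F^{n,i}$ be the graph on $V(F)$ in which distinct vertices are adjacent if the number of walks of length $n$ between them in $F$ lies in $[2^i,2^{i+1})$.

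\begin{lem}\label{lem:auxiliary}
If $G$ is non-amenable, then for some $n,i$ the graph $G^{n,i}$ has positive degree and spectral radius at most $\rho$.
\end{lem}

\begin{proof}
Let $d$ be the degree of $G$ and let $\rho_0$ be its spectral radius. Non-amenability implies $\rho_0<1$ \cite{Do}. At most $d^n\rho_0^n$ of the $d^n$ walks of length $n$ from $o$ end at $o$. So for large $n$ at least $d^n/2$ of them end elsewhere.

The graph $G^{n,i}$ has edges for at most $J=1+n\log_2d$ integers $i\ge 0$. Hence for one of these its degree $K$ satisfies $2^{i+1}K\ge d^n/(2J)$. Its adjacency matrix is bounded entrywise by $2^{-i}$ times the $n$-th power of the adjacency matrix of $G$. So its spectral radius is at most
$$\frac{d^n\rho_0^n}{2^iK}\le 4J\rho_0^n,$$
which tends to zero as $n\to\infty$.
\end{proof}

On $T_d$, let $P_R$ denote averaging over the sphere of radius $R$.

\begin{lem}\label{lem:gaussian}
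Let $\xi,\xi'$ be independent copies of $\xi^\theta$ and let $\alpha=\max(\theta,(d-1)^{-1/2})$. Then the norm of $P_R$ on $L^2_0(\xi,\xi')$ is $O(R\alpha^R)$ as $R\to\infty$.
\end{lem}

\begin{proof}
The pair $(\xi,\xi')$ is a tree-indexed Markov chain with state space $\R^2$. Its transition operator multiplies Hermite polynomials of total degree $j$ by $\theta^j$, so it has norm $\theta$ on functions of mean zero. Suppose $f\in L^2_0(\xi,\xi')$ and $f(o)$ depends only on labels within tree distance $r$ of $o$. For $|o-v|>2r$, condition on the labels at the closest points of the $r$-balls around $o$ and $v$. This gives
$$|\E[f(o)f(v)]|\le\theta^{|o-v|-2r}\|f\|^2.$$
So $|\E[f(o)f(v)]|\le C_f\,h(v)$ for all $v$, where $h(v)=\alpha^{|o-v|}$ and $C_f$ is a constant.

Observe that $P_1h\le\lambda h$, where $\lambda=((d-1)\alpha+\alpha^{-1})/d$. Thus $\langle f,P_1^{2n}f\rangle\le C_f\lambda^{2n}$. As in Lemma \ref{lem:iid}, it follows that $\|P_1\|\le\lambda$.

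Finally, $P_R=\varphi_R(P_1)$, where $\varphi_0(x)=1$, $\varphi_1(x)=x$ and
$$(d-1)\varphi_{R+1}(x)=dx\,\varphi_R(x)-\varphi_{R-1}(x).$$
For $x\in[-\lambda,\lambda]$, both roots of $(d-1)y^2-dxy+1$ have modulus at most $\alpha$. So $|\varphi_R(x)|=O(R\alpha^R)$ uniformly on this interval.
\end{proof}

\section{From the key lemma to the theorems}\label{sec:reduction}

This section proves the three theorems of the introduction, assuming Lemma \ref{lem:key}.

\begin{proof}[Proof of Theorem \ref{thm:rule} from Lemma \ref{lem:key}]
Take $n,i$ from Lemma \ref{lem:auxiliary} and let $K$ be the degree of $G^{n,i}$. Take $L,\eps$ from Lemma \ref{lem:key}(3) with $H=G^{n,i}$.

Given a graph $F$ of maximum degree at most $d$, obtain $H(F)$ from $F^{n,i}$ by deleting all edges at vertices of degree greater than $K$. Note that $H(G)=G^{n,i}$. Declare that a coloring of $F$ obeys the rule at $v$ if it obeys $\Pi(K,L)$ on $H(F)$ at $v$. This depends only on a colored ball of bounded radius in $F$, so it is a local rule. The two conclusions are parts (1) and (3) of Lemma \ref{lem:key}.
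\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $G$ is non-amenable of degree $d$ and $F_n$ converges locally-globally to $\cB(G)$. Only $o(|V(F_n)|)$ vertices have degree greater than $d$. Deleting their edges does not affect the limit, so we may assume there are none.

Let $r$ and $k$ be the radius and alphabet size of the rule in Theorem \ref{thm:rule}. Some element of $Q_{r,k}(F_n)$ gives mass zero to the forbidden balls. Every element of $Q_{r,k}(\cB(G))$ gives them mass at least $\eps$. So these sets are at Hausdorff distance at least $\eps$ for every $n$, a contradiction.

If $G$ is amenable, then the subgraphs induced on a F\o lner sequence converge locally to $G$ and form a hyperfinite sequence \cite{BLPS,Sc}. A locally convergent hyperfinite sequence whose sizes tend to infinity converges locally-globally to the Bernoulli graphing of its local limit \cite{HLS,El}.
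\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:many} from Lemma \ref{lem:key}]
Fix $\theta$ and take $R,K$ from Lemma \ref{lem:key}(2). If $F$ has maximum degree at most $d$, let $H(F)$ join the vertices at distance exactly $R$ in $F$. It has maximum degree at most $K$. The two preceding arguments, with part (2) of Lemma \ref{lem:key} in place of part (3), show that $\cG_\theta$ is not a local-global limit.

The norm of $P_R$ on $L^2_0(\xi^\theta)$ is the supremum of
$$\frac{|\operatorname{Cov}(f(o),P_Rf(o))|}{\operatorname{Var}(f(o))}$$
over non-constant factors $f$ with finitely many values. So it is determined by the sets $Q_{R,k}(\cG_\theta)$. Testing on $f=\xi^\theta$ shows that it is at least $\theta^R$. By Lemma \ref{lem:gaussian}, for $(d-1)^{-1/2}<\theta<1$,
$$\lim_{R\to\infty}\|P_R\|^{1/R}=\theta.$$
Therefore these graphings are pairwise inequivalent. They are ergodic because $\|P_R\|<1$ for large $R$.
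\end{proof}

\section{Solutions on finite graphs}\label{sec:finite}

This section proves Lemma \ref{lem:key}(1). Let $H$ be a finite simple graph of maximum degree at most $K$, and let $V_K$ be its set of vertices of degree $K$. A ball of radius $2L$ has at most $K^{2L+1}$ vertices. So we can greedily choose names $c_v\in C$ such that (R1) holds everywhere.

For $v\in V_K$ and $1\le i\le 4s$, define a linear functional on $\F^{E(H)}$ by
$$f_{v,i}(y)=\sum_{u\sim v}M_{i,c_u}\,y_{uv}.$$

\begin{lem}\label{lem:rank}
For every $S\subset V_K$, the functionals $f_{v,i}$ with $v\in S$ span a space of dimension at least $3s|S|$.
\end{lem}

\begin{proof}
Given a linear order on $V(H)$, call $v\in S$ {\bf early} if at least $4s$ of its neighbors come after it. In a uniformly random order, the number of later neighbors of $v$ is uniform on $\{0,\ldots,K\}$. So $v$ is early with probability $1-4s/(K+1)\ge 3/4$. Fix an order with at least $3|S|/4$ early vertices.

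It suffices to show that the $f_{v,i}$ with $v$ early are linearly independent. Suppose $\sum\lambda_{v,i}f_{v,i}=0$ is a nontrivial relation among them, and let $v$ be the last vertex with a nonzero coefficient. If $u$ is a later neighbor of $v$, then the coefficient of $y_{uv}$ in the relation is $\sum_i\lambda_{v,i}M_{i,c_u}$, and it must vanish. There are at least $4s$ such neighbors and their names are distinct. Every $4s\times 4s$ submatrix of $M$ is invertible, so $\lambda_{v,i}=0$ for all $i$. This is a contradiction.
\end{proof}

We use {\bf Rado's theorem} \cite{Ra} in the following form. Let $(A_j)_{j\in J}$ be a finite family of finite subsets of a vector space. Suppose that $\bigcup_{j\in J'}A_j$ spans a space of dimension at least $|J'|$ for every $J'\subset J$. Then there is a linearly independent family $(a_j)_{j\in J}$ with $a_j\in A_j$.

\begin{proof}[Proof of Lemma \ref{lem:key}(1)]
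For each $v\in V_K$, take $3s$ copies of the set $\{f_{v,i}:1\le i\le 4s\}$. By Lemma \ref{lem:rank}, Rado's theorem applies to this family. So there are sets $I_v$ of size $3s$ such that the functionals $f_{v,i}$, for $v\in V_K$ and $i\in I_v$, are linearly independent. For $v\notin V_K$, choose any $I_v$ of size $3s$. Let $N_v=\{c_u:u\sim v\}$.

All of the tags $\tau_v$ are now fixed. By linear independence, there exists $y\in\F^{E(H)}$ with
$$f_{v,i}(y)=M_{i,\tau_v}\qquad\textrm{for all } v\in V_K,\ i\in I_v.$$
Set $x_v(c_u)=y_{uv}$ for $u\sim v$, and $x_v=0$ outside $N_v$. Then (R2) and (R3) hold at every vertex.
\end{proof}

\section{Forcing}\label{sec:forcing}

This section shows that a color cannot disappear unless many of the neighboring colors disappear with it. Let $H$ be $K$-regular. Call a symbol $(\tau,x)\in\cA$ {\bf valid} if it satisfies the equations (\ref{eqn:check}) prescribed by its own tag.

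\begin{lem}\label{lem:distance}
If $(\tau,x)$ and $(\tau',x')$ are distinct valid symbols, then $x$ and $x'$ differ in at least $2s-1$ coordinates.
\end{lem}

\begin{proof}
Let $I,I'$ be the sets of rows named by $\tau,\tau'$. Then $|I\cap I'|\ge 2s$. The vector
$$(x-x',\ 1_{\{\tau'\}}-1_{\{\tau\}})\in\F^{C\sqcup\cT}$$
is nonzero and is annihilated by the rows of $M$ in $I\cap I'$. Any $2s$ columns of $M$ are linearly independent on these rows. So the vector has at least $2s+1$ nonzero entries, and at most two of them are indexed by $\cT$.
\end{proof}

Let $z,z':V(H)\to\cA$. We use primes for the components of $z'$. A vertex $v$ is {\bf clean} if both colorings obey $\Pi(K,L)$ at every vertex of $B(v,L)$. The {\bf displacement} of the pair $(z,z')$ at $v$ is
$$\Delta(v)=\inf\{\dist(v,w):z'(w)=z(v)\}\in\{0,1,\ldots,\infty\}.$$

\begin{lem}\label{lem:forcing}
Let $v$ be clean and let $0\le j\le L-2$.
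\begin{enumerate}
\item Suppose $u\sim v$, $u'\in B(u,j)$ and $z'(u')=z(u)$. Then $B(v,L)$ contains a unique vertex $v'$ with $c'_{v'}=c_v$, and $v'\sim u'$.
\item If fewer than $s$ neighbors $u$ of $v$ have $\Delta(u)>j$, then $\Delta(v)\le j+2$.
\item Suppose any two distinct vertices of $H$ have at most $K/2$ common neighbors. If $z(v)\ne z'(v)$, then $z(u)\ne z'(u)$ for at least $s$ neighbors $u$ of $v$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By (R2), $c_v\in N_u=N'_{u'}$. So $u'$ has a neighbor $v'$ with $c'_{v'}=c_v$. It lies in $B(v,j+2)\subset B(v,L)$. Uniqueness follows from (R1) for $z'$ at $v$.

(2) Let $U$ be the set of neighbors of $v$ with displacement at most $j$. Then $|U|\ge K-s+1$. For each $u\in U$, choose $u'$ as in (1). The resulting vertex $v'\in B(v,j+2)$ is the same for all $u\in U$. By (R2), $c_u=c'_{u'}\in N_v\cap N'_{v'}$ and
$$x'_{v'}(c_u)=x'_{v'}(c'_{u'})=x'_{u'}(c'_{v'})=x_u(c_v)=x_v(c_u).$$
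So $x_v$ and $x'_{v'}$ agree on at least $K-s+1$ elements of $N_v\cap N'_{v'}$. They vanish outside $N_v$ and $N'_{v'}$ respectively, and each of these sets has size $K$. Hence they differ in at most $2s-2$ coordinates. Both $z(v)$ and $z'(v')$ are valid, so Lemma \ref{lem:distance} implies $z'(v')=z(v)$.

(3) Suppose $z$ and $z'$ differ at fewer than $s$ neighbors of $v$. Apply the proof of (2) with $j=0$, so that $u'=u$. Then $v$ and $v'$ have at least $K-s+1>K/2$ common neighbors. So $v'=v$ and $z'(v)=z(v)$.
\end{proof}

We will also need to know that independent approximate solutions rarely agree.

\begin{lem}\label{lem:independent}
Let $H$ be an $\Aut(G)$-invariant $K$-regular graph on $V$. Let $z,z'$ be independent copies of an invariant random coloring that violates $\Pi(K,L)$ at $o$ with probability at most $\eps$. Then
$$\P(z(o)=z'(o))\le|B(o,L)|^{-1}+\eps.$$
\end{lem}

\begin{proof}
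When (R1) holds at $o$, a given symbol $\sigma$ occurs at most once in $B(o,L)$. Taking expectations gives
$$|B(o,L)|\,\P(z(o)=\sigma)\le 1+\eps|B(o,L)|.$$
The probability of agreement is at most $\max_\sigma\P(z(o)=\sigma)$.
\end{proof}

\section{Regular trees}\label{sec:trees}

On a tree, Lemma \ref{lem:forcing}(3) applies, and so forcing and expansivity can be combined directly.

\begin{proof}[Proof of Lemma \ref{lem:key}(2)]
Let $\xi,\xi'$ be independent copies of $\xi^\theta$. By Lemma \ref{lem:gaussian}, we can choose $R$ so that $K\ge 16$ and $P=P_R$ has norm at most $\rho$ on $L^2_0(\xi,\xi')$.

If $v\ne v'$ and $|u-v|=|u-v'|=R$, then $u$ lies in the branch of $T_d$ at $v$ which contains $v'$. So $v$ and $v'$ have at most $K/d$ common neighbors in $H$.

Let $L=2$ and $\eps=\delta/(4K^3)$. Suppose a factor $\Phi(\xi)$ violates $\Pi(K,2)$ at $o$ with probability less than $\eps$. For $0\le t\le\pi/2$, define
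$$z_t=\Phi(\xi\cos t+\xi'\sin t),\qquad A_t=\{v:z_t(v)\ne z_0(v)\},\qquad a(t)=\P(o\in A_t).$$
The labeling $\xi\cos t+\xi'\sin t$ has the same law for all $t$. Each indicator $1_{\{\Phi(\xi)(o)=\sigma\}}$ can be approximated in $L^1$ by bounded continuous functions of finitely many labels. It follows that $a$ is continuous. Also $a(0)=0$, and $a(\pi/2)>1/2$ by Lemma \ref{lem:independent}. So there is $t$ with $a(t)=\delta$.

By Lemma \ref{lem:forcing}(3), every vertex of $A_t$ that is clean for $(z_0,z_t)$ lies in $A_t^+$. Since $A_t$ is a factor set of $(\xi,\xi')$ and $|B(o,2)|\le K^3$, Lemma \ref{lem:expansivity} gives
$$\delta=\P(o\in A_t)\le\P(o\in A_t^+)+\P(o\textrm{ is not clean})<\delta/2+2K^3\eps=\delta.$$
This is a contradiction.
\end{proof}

\section{General transitive graphs}\label{sec:general}

This section proves Lemma \ref{lem:key}(3), and we assume its hypotheses. Distinct vertices of $H$ may now have almost the same neighbors. So we have to rule out the possibility that colors drift gradually away from their original positions as the labels are resampled.

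Let $b(j)=|B(o,j)|$. Then $b(j)\le K^{j+1}$. Also $b(j)\to\infty$, because the spectral radius of $H$ is less than $1$. We choose constants in the following order.
\begin{itemize}
\item Let $\kappa=1/(32K^2)$, and choose an integer $k\ge 1$ with $\rho^{2k}\le\kappa\delta/2$.
\item Choose an integer $n\ge 1$ so large that $\eta=2^{-n}$ and $\ell=2k+2n$ satisfy
\begin{equation}\label{eqn:constants}
6\eta\log(b(\ell)+1)\le\log 2,\qquad 3\eta\le\kappa,\qquad 3\eta\,b(k)\le\delta/2.
\end{equation}
This is possible because $\log b(\ell)$ grows at most linearly in $n$.
\item Choose $L\ge 2\ell$ with $b(L)\ge 2/\kappa$, and let $\eps=\eta/(8b(L))$.
\end{itemize}

Suppose, for a contradiction, that a factor of iid $\Phi(\omega)$ violates $\Pi(K,L)$ at $o$ with probability less than $\eps$. We may assume $\Phi$ has finite range. Indeed, replace the color at each vertex by its most likely value given the labels in a large ball of $G$ around that vertex, breaking ties by a fixed order on $\cA$. This is equivariant, and it changes the color at $o$ with arbitrarily small probability.

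A pair of labelings $(\omega,\omega')$ is {\bf $p$-correlated} if $\omega'$ is obtained from $\omega$ by independently keeping each label with probability $p$ and resampling it otherwise. Let $\Delta_p$ be the displacement of $(\Phi(\omega),\Phi(\omega'))$ at $o$. Let
$$q(p)=\P(\Delta_p=0).$$
Because $\Phi$ has finite range, $q$ is a polynomial. Call $p$ {\bf good} if $\P(\Delta_p>\ell)\le\eta$.

\begin{prop}\label{prop:doubling}
If $p$ is good, then $q(p^2)\ge\kappa$ and $p^2$ is good.
\end{prop}

\begin{proof}[Proof of Lemma \ref{lem:key}(3) from Proposition \ref{prop:doubling}]
Since $q(1)=1$, some $p<1$ is good. By induction, $q(p^{2^j})\ge\kappa$ for all $j\ge 1$. So $q(0)\ge\kappa$. But Lemma \ref{lem:independent} gives
$$q(0)\le b(L)^{-1}+\eps\le\kappa/2+\kappa/3,$$
a contradiction.
\end{proof}

\subsection{Two resamplings}

The rest of this section proves Proposition \ref{prop:doubling}. Fix a good $p$. Let $\omega'$ and $\omega''$ be $p$-correlated with $\omega$ and conditionally independent given $\omega$. Then $(\omega',\omega'')$ is $p^2$-correlated. Let $z,z',z''$ be the images of the three labelings under $\Phi$. The triples $(\omega_v,\omega'_v,\omega''_v)$ are iid, so Lemmas \ref{lem:expansivity} and \ref{lem:iid} apply to their factors.

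If there is exactly one $w\in B(v,\ell)$ with $z'(w)=z(v)$, let $X'_v=w$. Otherwise let $X'_v=*$. Define $X''_v$ in the same way from $z''$. Call $v$ {\bf tame} if all three colorings obey the rule throughout $B(v,L)$ and neither $X'_v$ nor $X''_v$ is $*$. By (R1) and the assumption that $p$ is good,
\begin{equation}\label{eqn:tame}
\P(v\textrm{ is not tame})\le 2\eta+3b(L)\eps\le 3\eta.
\end{equation}
Since $\ell\le L-2$, Lemma \ref{lem:forcing}(1) implies
\begin{equation}\label{eqn:edges}
X'_u\sim X'_v\ \textrm{ and }\ X''_u\sim X''_v\quad\textrm{whenever $u\sim v$ are both tame.}
\end{equation}

\begin{claim}\label{claim:transport}
For every $j\ge 0$,
$$\P(\Delta_{p^2}\le j)\ge\P\big(o\textrm{ is tame and }\dist(X'_o,X''_o)\le j\big).$$
\end{claim}

\begin{proof}
Let $S_j$ be the set of tame vertices $v$ with $\dist(X'_v,X''_v)\le j$. If $v\in S_j$, then $z'(X'_v)=z(v)=z''(X''_v)$. So the displacement of $(z',z'')$ at $X'_v$ is at most $j$.

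The map $X'$ is injective on tame vertices. Indeed, $X'_v=X'_w$ implies $z(v)=z(w)$ and $\dist(v,w)\le 2\ell\le L$, and so $v=w$ by (R1). Mass transport, applied to $m(v,w)=\P(v\in S_j,\ X'_v=w)$, now shows that $X'(S_j)$ has the same density as $S_j$.
\end{proof}

\begin{claim}\label{claim:collision}
The set $S_0$ of tame vertices $v$ with $X'_v=X''_v$ has density at least $\kappa$.
\end{claim}

\begin{proof}
Write $\Ent$ for Shannon entropy, and let $u\sim o$. The variable $X'_u$ takes at most $b(\ell)+1$ values. If $o$ and $u$ are both tame, then it is one of the $K$ neighbors of $X'_o$, by (\ref{eqn:edges}). Reveal first whether both vertices are tame. Then (\ref{eqn:constants}) and (\ref{eqn:tame}) give
$$\Ent(X'_u\mid X'_o,\omega)\le\log 2+\log K+6\eta\log(b(\ell)+1)\le\log(4K).$$

Let $\zeta_v$ consist of the coin and the fresh label used to produce $\omega'_v$. Then $X'$ is an equivariant finite range function of $(\omega,\zeta)$. So Lemma \ref{lem:entropy} implies
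$$\Ent(X'_o\mid\omega)\le(1-\rho)^{-1}\log(4K)\le 2\log(4K).$$
Given $\omega$, the variables $X'_o$ and $X''_o$ are independent and identically distributed. By Jensen's inequality, every probability vector $\pi$ satisfies $\sum_i\pi_i^2\ge e^{-\Ent(\pi)}$. A second application of Jensen's inequality gives
$$\P(X'_o=X''_o)\ge e^{-\Ent(X'_o\mid\omega)}\ge(4K)^{-2}=2\kappa.$$
Hence $S_0$ has density at least $2\kappa-3\eta\ge\kappa$.
\end{proof}

\subsection{Restoring the displacement bound}

The two claims give agreement on a set of density at least $\kappa$. We now use expansivity and forcing to bound the displacement at almost every vertex.

\begin{proof}[Proof of Proposition \ref{prop:doubling}]
Claims \ref{claim:transport} and \ref{claim:collision} imply $q(p^2)\ge\kappa$.

Let $a\ge\kappa$ be the density of $S_0$. If $B(o,k)$ misses $S_0$, then $P^k1_{S_0}(o)=0$. By Chebyshev's inequality and Lemma \ref{lem:iid}, the probability of this event is at most
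$$a^{-2}\|P^k(1_{S_0}-a)\|^2\le\rho^{2k}/a\le\delta/2.$$
By (\ref{eqn:constants}) and (\ref{eqn:tame}), the probability that some vertex of $B(o,k)$ is not tame is also at most $\delta/2$.

Outside these two events, a path of tame vertices of length at most $k$ joins $o$ to $S_0$. By (\ref{eqn:edges}), its images under $X'$ and $X''$ are walks, and they have a common endpoint. So $\dist(X'_o,X''_o)\le 2k$. Claim \ref{claim:transport} gives
$$\P(\Delta_{p^2}>2k)\le\delta.$$

For $0\le j\le n$, let $A_j$ be the set of vertices at which the displacement of $(z',z'')$ exceeds $2k+2j$. Let $a_j$ be its density. Then $a_j\le a_0\le\delta$. For $j<n$, Lemma \ref{lem:forcing}(2) shows that every vertex of $A_{j+1}$ that is clean for $(z',z'')$ lies in $A_j^+$. So by Lemma \ref{lem:expansivity},
$$a_{j+1}\le a_j/2+2b(L)\eps.$$
Therefore
$$\P(\Delta_{p^2}>\ell)=a_n\le 2^{-n}\delta+4b(L)\eps\le\eta,$$
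and $p^2$ is good.
\end{proof}

\appendix

\section{An entropy inequality}\label{sec:entropy}

This appendix proves the inequality used in Claim \ref{claim:collision}. It is a conditional form of the edge-vertex inequality of Cs\'oka, Harangi and Vir\'ag \cite{CHV}. We give a proof because our variables take values in the vertex set itself.

\begin{lem}\label{lem:entropy}
Let $G$ and $H$ be as in Lemma \ref{lem:key}(3), and let $\omega,\zeta$ be independent iid labelings. For $v\in V$, let $X_v=X_v(\omega,\zeta)\in V\cup\{*\}$ take finitely many values and depend on finitely many labels. Suppose $X_{gv}(g\omega,g\zeta)=gX_v(\omega,\zeta)$ for all $g\in\Aut(G)$, where $g$ fixes $*$. Then
$$\frac1K\sum_{u\sim o}\Ent(X_u\mid X_o,\omega)\ge(1-\rho)\Ent(X_o\mid\omega).$$
\end{lem}

\begin{proof}
Let $(t_w)_{w\in V}$ be iid uniform times, independent of $(\omega,\zeta)$. Let $\cF_w$ be generated by $\omega$, all of the times, and the labels $\zeta_y$ with $t_y<t_w$. Define the conditional mutual information
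$$h_w(v)=I(X_v;\zeta_w\mid\cF_w).$$
Then $h_{gw}(gv)=h_w(v)$ for $g\in\Aut(G)$. Also $h_w(v)=0$ when $v$ and $w$ are far apart in $G$.

Reveal the labels $\zeta_w$ in order of their times. Only finitely many of them affect $X_o$ and $X_u$, and the others are independent of these. So the chain rule gives
$$\Ent(X_o\mid\omega)=\sum_wh_w(o),$$
$$\Ent(X_o,X_u\mid\omega)=\sum_wI(X_o,X_u;\zeta_w\mid\cF_w)\ge\sum_w\max(h_w(o),h_w(u)).$$
Subtract, sum over $u\sim o$ and apply mass transport to obtain
\begin{equation}\label{eqn:gradient}
\sum_{u\sim o}\Ent(X_u\mid X_o,\omega)\ge\sum_w\sum_{u\sim o}(h_w(u)-h_w(o))_+=\sum_v\sum_{u\sim v}(h_o(u)-h_o(v))_+,
\end{equation}
where $x_+=\max(x,0)$.

For finite $A\subset V$, the number of edges of $H$ leaving $A$ is
$$K|A|-K\langle 1_A,P1_A\rangle_{\ell^2(V)}\ge K(1-\rho)|A|.$$
Integrate this over the level sets of the finitely supported function $h_o$. It follows that the right-hand side of (\ref{eqn:gradient}) is at least $K(1-\rho)\sum_vh_o(v)$. By mass transport again, $\sum_vh_o(v)=\sum_wh_w(o)=\Ent(X_o\mid\omega)$.
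\end{proof}

\end{document}
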